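# Spectral sets of integers of cardinality $p^aq^b$ tile

Claude

*Autonomous unpublished manuscript*

**Abstract.** Coven and Meyerowitz characterized the finite tiles of $\mathbb Z$ whose cardinality has at most two prime factors, and Łaba deduced that these tiles are spectral. We prove the converse: every spectral set of cardinality $p^aq^b$, in $\mathbb Z$ or in any finite cyclic group, tiles. There is no restriction on the order of the group. In particular, Fuglede's conjecture holds for all sets of at most 29 integers. We also prove that every spectral set in $\mathbb Z_{p^nd}$ tiles when $d$ is odd and square-free.

## 1. Introduction

A *spectral pair* in $\mathbb Z_N$ consists of a nonempty set $A\subseteq\mathbb Z_N$ and a set $B$ of characters that restrict to an orthogonal basis of $\ell^2(A)$. We then call $A$ *spectral*. The set $A$ *tiles* if $A\oplus C=\mathbb Z_N$ for some $C$. Both notions are defined in the same way in $\mathbb Z$ and $\mathbb R$.

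Fuglede [7] conjectured that a set is spectral if and only if it tiles. This is false in high dimensions [17], and by a recent preprint also in dimension two [20]. In dimension one, the implication from tiling to spectrality follows from the Coven–Meyerowitz conjecture [1, 9, 2]. That conjecture was proved in [1] for cardinalities $p^aq^b$, and a general proof is given in Prajapati's preprint [13].

The implication from spectrality to tiling is open in dimension one. By Dutkay–Lai [2] and the rationality theorem of Fu–Song [6] (see also [10]), it is equivalent to the same implication in all groups $\mathbb Z_N$. The best results known to me cover the following cases:

- $N=p^aq^b$ (Song–Wang [15], and independently Fan–Kiss [5]);
- $N$ square-free (Tan–Zhang [16]);
- $N=p^nqr$ (Zhang [19]), and $N=p^2q^2r$ with $r>p^2q^2$ (Fallon–Kiss–Mayeli–Somlai [3]);
- $N$ arbitrary and $|A|\le5$ (Kolountzakis–Matolcsi [8]).

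The first three restrict the group. They do not settle the case of $p^aq^b$ integers, because the denominators of a spectrum can contain primes that do not divide the cardinality. We remove this restriction.

**Theorem 1.** *Let $N$ be arbitrary, and let $(A,B)$ be a spectral pair in $\mathbb Z_N$ with $m=|A|$. If $\gcd(m,N)$ has at most two distinct prime factors, then $A$ tiles $\mathbb Z_N$. The complement can be chosen to depend only on $B$.*

**Corollary 2.** *Let $m$ have at most two distinct prime factors.*

1. *A set $A$ of $m$ integers is spectral if and only if it tiles $\mathbb Z$. The set $A+[0,1)$ is spectral if and only if it tiles $\mathbb R$.*
2. *A bounded measurable set $\Omega\subset\mathbb R$ of measure $1$ that has a spectrum of period $m$ tiles $\mathbb R$.*

The main step deletes the primes that do not divide $m$.

**Theorem 3.** *Let $(A,B)$ be a spectral pair of size $m$ in $\mathbb Z_{r^n}\times\mathbb Z_{N'}$, where $r$ is a prime not dividing $mN'$. Suppose that $r$ is odd, or that $r=2$ and $N'$ has at most two distinct prime factors. Then deleting the $r$-coordinate from $A$ and $B$ gives a spectral pair of size $m$ in $\mathbb Z_{N'}$.*

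For odd $r$ and $n=1$ this is the elimination theorem of [16]. The prime $2$ is the hard case. Theorem 3 also gives an extension of the square-free theorem.

**Theorem 4.** *Let $p$ be any prime, and let $d$ be odd, square-free and prime to $p$. Every spectral set in $\mathbb Z_{p^nd}$ tiles.*

The full one-dimensional conjecture is not settled here. The first cardinality not covered is $30$.

**Method and credit.** In his proof for $\mathbb Z_p\times\mathbb Z_{p^n}$, Zhang [18] reads vanishing character sums as equidistribution of digits, following Shi [14]. He extracts divisibility from this, and he shrinks a spectral pair by deleting a digit of the set together with the dual digit of the spectrum. We apply this scheme to the projections attached to residue classes.

The use of a quadratic identity for $r$-adic descent comes from [16]. Reduction modulo a prime not dividing $m$ was used by Malikiosis [11]. The trees of Section 4 are a two-prime version of the homogeneous trees of [4], and the two types in Section 3 were suggested by the two causal orders of a bipartite unitary process [12]. The proofs of Theorems 1, 3 and 4 are self-contained. In particular, Sections 3 and 4 contain a short proof of the known case $N=p^aq^b$.

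## 2. Digits and equidistribution

Identify $\mathbb Z_N$ and its dual with $\prod_\ell\mathbb Z_{\ell^{n_\ell}}$ through
$$\chi_b(a)=\prod_\ell e^{2\pi i\,a_\ell b_\ell/\ell^{n_\ell}}.$$
Write $\chi(X)=\sum_{a\in X}\chi(a)$, and fix a spectral pair $(A,B)$ of size $m$.

For a prime $\ell$, with $n=n_\ell$, we number the digits of $a$ and $b$ in opposite directions:
$$a_\ell=\sum_{j=1}^n x_j\ell^{j-1},\qquad b_\ell=\sum_{j=1}^n y_j\ell^{n-j}.$$
We call $x_j$ and $y_j$ the digits at *level* $j$. For $0\le i\le n$, the *$\ell$-classes at cut $i$* are obtained by partitioning $A$ according to $x_1,\dots,x_i$, and $B$ according to $y_{i+1},\dots,y_n$. As $i$ grows, the classes of $A$ shrink and those of $B$ grow.

Let $\operatorname{lev}_\ell(b,b')$ be the largest level at which $b$ and $b'$ differ, or $0$ if there is none. The $\ell$-part of $\chi_{b-b'}$ has order $\ell^{\operatorname{lev}_\ell(b,b')}$. The points $b,b'$ lie in different classes at cut $i$ exactly when $i<\operatorname{lev}_\ell(b,b')$.

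The pair $(B,A)$ is also spectral. Exchanging $A$ and $B$ reverses the order of the cuts and turns each statement into its *dual*.

**Lemma 5.** *Let $b\ne b'$ lie in $B$. Let $X\subseteq A$ be an intersection of $\ell$-classes, for distinct primes $\ell$, at cuts $i_\ell<\operatorname{lev}_\ell(b,b')$. Then $\chi_{b-b'}(X)=0$.*

*Suppose that one of these primes is $q$, with $\operatorname{lev}_q(b,b')=j$ and $i_q=j-1$. Let $X_x$ be the part of $X$ with $q$-digit $x$ at level $j$, and let $\chi'$ denote the prime-to-$q$ part of a character. Then $\chi'_{b-b'}(X_x)$ is independent of $x\in\mathbb Z_q$.*

*Proof.* Suppose that $\chi(Z)=0$ for a set $Z$, and that the $q$-part of $\chi$ has order $q^j>1$. The polynomial $\Phi_{q^j}(t)=\sum_{x<q}t^{xq^{j-1}}$ is irreducible over the field generated by the values of $\chi'$. Hence the sum of $\chi'$ over $\{a\in Z:a_q\equiv s\bmod q^j\}$ depends only on $s\bmod q^{j-1}$. In particular, $\chi$ sums to zero on each residue class of $Z$ modulo $q^{j-1}$. Start from $Z=A$ and apply this to one prime at a time. ∎

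Let $K=\mathbb Q(e^{2\pi i/N})$. The space $K^A$ has the orthogonal bases $(\delta_a)_{a\in A}$ and $(\chi_b)_{b\in B}$. For $X\subseteq A$ and $Y\subseteq B$, let $P_X$ and $Q_Y$ be the corresponding coordinate projections. The coefficient of $\chi_{b'}$ in $P_X\chi_b$ is $\chi_{b-b'}(X)/m$. Lemma 5 therefore gives two commutation rules.

- **(C1)** If $P,Q$ belong to $p$-classes of $A,B$ at the same cut, then $PQ=QP$.
- **(C2)** If also $P',Q'$ belong to $q$-classes at a common cut, where $q\neq p$, then $(1-Q)PP'Q$ commutes with $Q'$.

Fix a prime $q$ and a level $j$. Let $S$ be a $q$-class of $A$ at cut $j-1$, and let $T$ be a $q$-class of $B$ at cut $j$. Split them by the digit at level $j$ into sets $S_x$ and $T_y$. Put $\omega=e^{2\pi i/q}$ and
$$M_k=\sum_x\omega^{kx}P_{S_x}\qquad(k\in\mathbb Z_q).$$
Then $M_kM_l=M_{k+l}$, and $M_k$ commutes with $Q_T$.

For $X\subseteq S$, $b\in T_y$ and $b'\in T_{y'}$, the coefficient of $\chi_{b'}$ in $P_XM_k\chi_b$ is
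$$\frac{\epsilon}{m}\sum_x\omega^{x(k+y-y')}\,\chi'_{b-b'}(X_x),\tag{1}$$
where $\epsilon$ is a root of unity.

An operator on $\operatorname{ran}Q_T$ has *degree* $k$ if it maps each $\operatorname{ran}Q_{T_y}$ into $\operatorname{ran}Q_{T_{y+k}}$. We extend such operators by zero. By (1) and Lemma 5, for $k\ne0$ we have
$$M_kQ_T=U_k+V_k,\qquad \deg U_k=0,\quad\deg V_k=k.\tag{2}$$
The entries of $V_k$ are $\epsilon\, q\,\chi'_{b-b'}(S_x)/m$, for any $x$. Also $U_k^*=U_{-k}$.

**Proof of Theorem 3 for odd $r$.** Take $q=r$. The degrees $0,k,2k$ are distinct, so squaring (2) gives $V_{2k}=V_k^2$. Choose $t\ge1$ with $2^t\equiv1\pmod q$. Then $V_k=V_k^{2^t}$.

The entries of $V_k$ are divisible by $q$ in $\mathbb Z[1/m][e^{2\pi i/N}]$, and hence by every power of $q$. Since $q\nmid m$, we get $V_k=0$.

Thus $\chi'_{b-b'}(S_x)=0$ for all $S$ and $x$ whenever $\operatorname{lev}_q(b,b')=j\ge1$. Summing gives $\chi'_{b-b'}(A)=0$. If $b\ne b'$ and $\operatorname{lev}_q(b,b')=0$, this equation is the original orthogonality relation. So the matrix $(\chi'_b(a))$ has orthogonal columns. It is nonsingular, and therefore deleting the $q$-coordinate is injective on $A$ and on $B$. ∎

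## 3. Tight rectangles for two primes

Fix distinct primes $p,q$, with exponents $\alpha,\beta\ge0$ in $N$. All computations in this section take place over a ring $\Bbbk$, in one of two settings.

- **(S0)** $N=p^\alpha q^\beta$ and $\Bbbk=K$.
- **(S2)** $N=2^\gamma p^\alpha q^\beta$ with $p,q,m$ odd, and $\Bbbk=\mathcal O/\mathfrak J$. Here $\mathcal O=\mathbb Z_{(2)}[e^{2\pi i/N}]$, and $\mathfrak J$ is the intersection of its maximal ideals.

In (S2), the operators of Section 2 have entries in $\mathcal O$, so their identities reduce modulo $\mathfrak J$. Roots of unity of $2$-power order reduce to $1$.

In both settings $m,p,q$ are invertible, and every integer is zero or invertible. The ring $\Bbbk$ is a product of fields, which $\operatorname{Gal}(K/\mathbb Q)$ permutes transitively. Hence
$$\phi\ne0\ \text{ and }\ \sigma(\phi)\psi=0\text{ for all }\sigma\in\operatorname{Gal}(K/\mathbb Q)\quad\Longrightarrow\quad\psi=0.\tag{3}$$

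### Nodes

A *class at position $(i,j)$* is a nonempty intersection of a $p$-class at cut $i$ with a $q$-class at cut $j$. A *node* is a rectangle $X\times Y\subseteq A\times B$ whose sides are classes at one specified position. Write $P_X=PP'$ and $Q_Y=QQ'$, where $P,Q$ belong to the $p$-classes and $P',Q'$ to the $q$-classes. Consider the conditions
$$\begin{aligned}
&\text{(I)}&&(1-Q)P_XQ_Y=0,&\qquad&\text{(I}^*)&&(1-P')Q_YP_X=0,\\
&\text{(II)}&&(1-Q')P_XQ_Y=0,&&\text{(II}^*)&&(1-P)Q_YP_X=0.
\end{aligned}$$
The node has *type I* if (I) holds and *type II* if (II) holds. It is *tight* if it has both types.

For $b,b'\in Y$, the character $\chi_{b-b'}$ is constant on $X$ over $\Bbbk$. Fix $(a,b)\in X\times Y$. The ranges of $P_XQ_Y$ and $Q_YP_X$ are then spanned by
$$\xi=1_X\chi_b\qquad\text{and}\qquad\eta=\chi_b(a)\,Q_Y\delta_a,$$
respectively, and
$$Q_Y\xi=|X|\,\eta,\qquad P_X\eta=\frac{|Y|}{m}\,\xi.\tag{4}$$

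**Lemma 6.** *Every node has type I or type II. Condition (I) is equivalent to (I\*), and (II) is equivalent to (II\*). A tight node satisfies $\xi=|X|\eta$ and $|X||Y|=m$ in $\Bbbk$.*

*Proof.* We first show that (I) or (II\*) holds. Let $\tilde X\supseteq X$ and $\tilde Y\supseteq Y$ be the $p$-classes. Suppose (I) fails, so that $\phi=\chi_{b-b_0}(X)\ne0$ for some $b_0\in B\setminus\tilde Y$. By Lemma 5, $b_0$ lies in the $q$-class of $Y$.

Let $\sigma$ raise roots of unity to the power $u$. Obtain $b_1$ from $b_0$ by replacing its $p$-coordinate with that of $b+u(b_0-b)$. Then $\chi_{b-b_1}(X)$ is a unit multiple of $\sigma(\phi)$. For $c\in\tilde Y\setminus Y$, the elements $c-b_1$ and $c-b_0$ have the same order. So $\chi_{c-b_1}(X)=0$ by Lemma 5 and Galois conjugation.

Let $a_0\in A\setminus\tilde X$. The dual of Lemma 5 gives the first equality in
$$\begin{aligned}
0&=\sum_{a'\in X}\chi_{-b_1}(a')\sum_{c\in\tilde Y}\chi_c(a'-a_0)
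=\sum_{c\in Y}\chi_c(-a_0)\,\chi_{c-b_1}(X)\\
&=\chi_b(-a)\,\chi_{b-b_1}(X)\sum_{c\in Y}\chi_c(a-a_0).
\end{aligned}$$
By (3) the last sum vanishes, which gives (II\*). Exchanging $p$ and $q$ shows that (II) or (I\*) holds.

Conditions (I) and (II) together say that $Q_Y\xi=\xi$. Conditions (I\*) and (II\*) together say that $P_X\eta=\eta$. By (4), each of these equations implies the other, as well as $|X||Y|=m$. The lemma now follows from the two alternatives above. ∎

Thus duality interchanges the two types, and so does exchanging $p$ and $q$.

### Gates

A *$q$-gate* at $p$-cut $i$ and level $j$ is a rectangle $X\times Y$, where $X$ is a class at $(i,j-1)$ and $Y$ is a class at $(i,j)$. Split its sides by the $q$-digit at level $j$. The nonempty rectangles $X_x\times Y$ are its *upper nodes*, and the nonempty rectangles $X\times Y_y$ are its *lower nodes*. A side *branches* if it has at least two nonempty parts.

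We define $p$-gates in the same way. Statements about $q$-gates hold for $p$-gates with the types interchanged.

**Lemma 7.** *Every $q$-gate has the following properties.*

1. *If a lower node has type II, then all upper nodes have type II. If an upper node has type I, then all lower nodes have type I.*
2. *All upper nodes have type I, or all lower nodes have type II.*
3. *If some lower node and some upper node are tight, then all nodes of the gate are tight. In that case either neither side branches, or all $X_x$ and $Y_y$ are nonempty.*

In the two cases of part 3, we call the gate a *wire* and a *switch*, respectively.

*Proof.* (1) The vector $\xi$ of an upper node is obtained from that of a lower node by applying a $q$-class projection at cut $j$. So the first claim follows from (C1). The second is its dual.

For the other parts we use the following observation. Suppose $Y$ branches and some upper node fails (I). Then $\chi_{b-b_0}(X_x)\ne0$ for some $b_0$ outside the $p$-class of $Y$ and for every $b\in Y$. By Lemma 5, $b_0$ lies in the $q$-class of $Y$. Let $y_0$ be its digit at level $j$, and choose $b\in Y$ with a different digit. Lemma 5 shows that $\chi'_{b-b_0}(X_x)=c\ne0$ for all $x\in\mathbb Z_q$. So all $X_x$ are nonempty and no upper node has type I.

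Dually, if $X$ branches and some lower node is not of type II, then all $Y_y$ are nonempty and no lower node has type II.

(2) Suppose an upper node is not of type I and a lower node is not of type II. The upper node has type II by Lemma 6. If $Y$ did not branch, the two nodes would have the same vector $\eta$, and the lower node would satisfy (II\*). So $Y$ branches, and dually $X$ branches.

By the observation, $X\times Y_{y_0}$ is a node and is not of type II. For $b'\in Y_{y_0}$, the sum $\chi_{b'-b_0}(X)$ is a unit multiple of $qc\neq0$. So this node is not of type I either, contradicting Lemma 6.

(3) If $Y$ does not branch, the two tight nodes have the same $\eta$. Their vectors $\xi$ are then proportional, so $X$ does not branch. The converse is dual.

Suppose both sides branch. All nodes are tight by the observation and part 1. Take $b\in Y_y$ and $b'\in Y_{y'}$ with $y\ne y'$. Tightness gives $\chi_{b-b'}(X)=0$, that is, $\sum_x|X_x|\omega^{x(y-y')}=0$. Taking Galois conjugates, we find that all $|X_x|$ equal $|X|/q\ne0$ in $\Bbbk$. The claim about the $Y_y$ is dual. ∎

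**Proposition 8.** *Every tight node at a position other than $(\alpha,\beta)$ is a lower node of a wire or a switch.*

*Proof.* Let $X\times Y$ be tight at $(i,j)$, and fix $b\in Y$. Consider the nodes that meet it at $(i+1,j)$, at $(i,j+1)$ and at $(i+1,j+1)$. Call them its *$p$-children*, *$q$-children* and *grandchildren*.

By Lemma 7(1), the $p$-children have type I and the $q$-children have type II. By Lemma 7(3), it suffices to find one tight child. If $i=\alpha$, then $Q=1$ and the $q$-children are tight. The case $j=\beta$ is symmetric.

Suppose that $i<\alpha$, that $j<\beta$, and that no child is tight. By Lemma 7(2) for both primes, all grandchildren are tight. Write them as $X_{ex}\times Y^+$, where $e\in\mathbb Z_p$ and $x\in\mathbb Z_q$ are the next digits. By Lemma 6, all occupied cells of the array $n_{ex}=|X_{ex}|$ have the same nonzero value in $\Bbbk$.

For a $q$-child, the vector $\xi=\sum_e1_{X_{ex}}\chi_b$ lies in $\operatorname{ran}Q_{Y^+}$. Since (I) fails, some $b_0\in Y^+$ differs from $b$ in the next $p$-digit and satisfies $\sum_e\chi_{b-b_0}(X_{ex})\ne0$. Hence column $x$ is not fully occupied. Symmetrically, no row is fully occupied, and the next $q$-digit is not constant on $Y^+$.

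It follows that two elements of $Y^+$ differ in both digits. By Lemma 5 and Galois conjugation, all Fourier coefficients of $(n_{ex})$ that are nontrivial in both variables vanish. Thus
$$n_{ex}+n_{e'x'}=n_{ex'}+n_{e'x}\quad\text{in }\Bbbk.$$
In (S0), choose $(e,x)$ occupied and $(e,x')$, $(e',x)$ empty. This contradicts positivity.

In (S2), the relation shows that the occupied cells form a set $(E\times F)\cup(E^c\times F^c)$, with $E\subset\mathbb Z_p$ and $F\subset\mathbb Z_q$ proper and nonempty. Since $p,q\ge3$, there are two occupied cells in one row, two in one column, and two that share neither.

The grandchildren are tight, so $\sum_{c\in Y^+}\chi_c(a-a')=0$ whenever $a,a'$ lie in different cells. Hence the array that counts $Y^+$ by its two digits has no nontrivial Fourier coefficients. It is constant, equal to $|Y^+|/pq\ne0$.

So some $b'\in Y^+$ differs from $b$ in the $q$-digit but not in the $p$-digit. Tightness of $X\times Y$ gives $\chi_{b-b'}(X)=0$, and therefore the column sums of $(n_{ex})$ agree in $\Bbbk$. This says that $|E|\equiv|E^c|\pmod2$, which is impossible for odd $p$. ∎

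For $b\in B$, the node at $(0,0)$ containing $A\times\{b\}$ is tight. Starting there, repeatedly choose a gate from Proposition 8 and pass to all of its upper nodes. We call the result a *$b$-tree*. Each $a\in A$ determines a branch, and this branch crosses each level of each prime exactly once.

## 4. From trees to tilings

In this section $N=p^\alpha q^\beta$. Let $X$ be a nonempty set whose digits agree up to position $(i,j)$. A *splitting tree* of $X$ is defined recursively. At $(\alpha,\beta)$ we stop. Otherwise we read the next digit of one of the two primes. This digit must be constant or equidistributed on $X$, and we continue in each nonempty part.

In the equidistributed case we say that the level is *split*. The *profile* of $a\in X$ is the set of pairs (prime, level) that are split along its branch.

**Lemma 9.** *Any two splitting trees of $X$ give each point the same profile.*

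*Proof.* We use induction on the number of unread digits. If both trees begin with the same prime, apply induction to each part.

Otherwise, let $\mathcal T_1$ begin with the $p$-digit $x$, with parts $X_x$, and let $\mathcal T_2$ be the other tree. We claim that $x$ has the same distribution as on $X$ at every vertex of $\mathcal T_2$ where it is still unread. Granting this, $\mathcal T_2$ splits that level on each branch exactly when $\mathcal T_1$ does. Moreover, intersecting $\mathcal T_2$ with $X_x$ and omitting the steps that read $x$ gives a splitting tree of $X_x$, with all other splits unchanged. Induction then finishes the proof.

The claim is clear if $x$ is constant, so let $x$ be equidistributed. Put $\mu(Z)=|Z|/|X|$. Let $V$ be a vertex of $\mathcal T_2$ reached by $q$-steps only, of which $t$ are splits, so that $\mu(V)=q^{-t}$. Suppose that $x$ is equidistributed on $V$, and that the next $q$-digit $u$ splits $V$ into parts $V_u$. We must show that the numbers
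$$n_{xu}=pq^{t+1}\mu(X_x\cap V_u)$$
all equal $1$. They satisfy $\sum_un_{xu}=q$ and $\sum_xn_{xu}=p$.

Partition $V_u$ into the vertices of $\mathcal T_2$ at which $x$ is about to be read. Their measures are powers of $1/q$, and $x$ is constant or equidistributed on each. Hence
$$n_{xu}\in\mathbb Z[1/q],\qquad n_{xu}-n_{x'u}\in p\,\mathbb Z[1/q].$$

Next partition $X_x\cap V$ into the vertices of $\mathcal T_1$ at which $u$ is about to be read. On the way to such a vertex, a $q$-level can be split only if its digit is nonconstant on the corresponding ancestor of $V$. So at most $t$ levels of $q$ have been split, and these vertices have measures in $q^{-t}\mathbb Z[1/p]$. Hence
$$n_{xu}\in\mathbb Z[1/p],\qquad n_{xu}-n_{xu'}\in q\,\mathbb Z[1/p].$$

The $n_{xu}$ are therefore nonnegative integers. For fixed $x$ they are congruent modulo $q$ and have sum $q$, so either all equal $1$ or one equals $q$. The same argument for fixed $u$ shows that every entry lies in $\{0,1,p\}$. Since $p\ne q$, all entries equal $1$. ∎

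**Proposition 10.** *Theorem 1 holds for $N=p^\alpha q^\beta$.*

*Proof.* In (S0), tight nodes satisfy $|X||Y|=m$ as integers. So every switch divides both of its sides into equal parts, and every $b$-tree is a splitting tree of $A$.

Fix a $b$-tree for each $b$, and let $I(a,b)$ be the profile of $a$ in it. By Lemma 9, $I(a,b)$ depends only on $a$.

Now read the branch of $a$ backwards. All lower nodes of its gates are tight. By the dual of Proposition 8, the branch extends to a splitting tree of $B$, in which it is the branch of $b$. By Lemma 9 for $B$, the profile $I(a,b)$ depends only on $b$ and $B$. Hence it is a constant $I$, determined by $B$, and $m=\prod_{(\ell,j)\in I}\ell$.

Let $C$ be the set of elements of $\mathbb Z_N$ whose digits at the places in $I$ vanish. This is the standard complement of [1], and $|A||C|=N$. Distinct $a,a'\in A$ are separated by some switch, so $v_\ell(a_\ell-a'_\ell)=j-1$ for some $(\ell,j)\in I$. No difference of elements of $C$ has this property. Thus $A\oplus C=\mathbb Z_N$. ∎

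## 5. Deleting the prime 2

Now let $N=2^\gamma p^\alpha q^\beta$ with $p,q,m$ odd. Section 3 applies modulo $\mathfrak J$, and the words *wire*, *switch* and *$b$-tree* refer to that setting. It shows only that the parts of a switch have the same parity. To make them equal in size, we lift enough tight nodes to characteristic zero.

We say that a condition holds *exactly* if it holds over $K$. The equivalences (I)⇔(I\*) and (II)⇔(II\*) also hold exactly. Indeed, put $W=P_XQ_Y$. Under (I), the operator $W^*W=Q'W$ has range in $\operatorname{ran}P'$ by (C1). Since $\operatorname{ran}W^*=\operatorname{ran}W^*W$, this gives (I\*). The other implications follow by symmetry and duality.

A *common vector* of a node $X\times Y$ is a nonzero $v\in K^A$ with $P_Xv=Q_Yv=v$.

**Lemma 11.** *A node with a common vector is tight modulo $\mathfrak J$. Common vectors of two intersecting nodes at the same $p$-cut are never orthogonal. An exactly tight node satisfies $|X||Y|=m$ in $\mathbb Z$.*

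*Proof.* The ring $\mathcal O$ is a semilocal Dedekind domain, and hence principal. Scale $v$ so that its coordinates generate $\mathcal O$. Since $v=P_XQ_Yv$, it reduces to a unit multiple of $\xi$. So $Q_Y\xi=\xi$ over $\Bbbk$, and the node is tight modulo $\mathfrak J$. In particular $|X|$ is odd.

Two intersecting nodes at the same $p$-cut have nested first sides $X'\subseteq X$, and their second sides share a point $b$. The inner product of their scaled common vectors therefore reduces to a unit multiple of $|X'|$, which is nonzero.

For an exactly tight node, $P_XQ_Y=Q_YP_XQ_Y$ is an orthogonal projection of trace $|X||Y|/m$. The nonzero vectors in its range are common vectors, so its rank is one. ∎

**Lemma 12.**

1. *If $X\times Y$ is a $q$-gate in which $Y$ branches and $X$ does not, then no lower node has type II modulo $\mathfrak J$.*
2. *Let $S,T,U_k$ be as in (2). For each wire $w=X_w\times Y_w\subseteq S\times T$ at level $j$ of $q$, choose $a_w\in X_w$ and put $\eta_w=Q_{Y_w}\delta_{a_w}$. Modulo $\mathfrak J$, the range of $U_k$ lies in the span of the $\eta_w$.*

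*Proof.* We work modulo $\mathfrak J$.

(1) Let the gate be at $p$-cut $i$ and level $j$, and take $(a,b)$ in a lower node. The branch of $a$ in a $b$-tree crosses level $j$ of $q$ through a wire or a switch, at some $p$-cut $g$. If $g\ge i$, the first side of that gate lies in $X$ and its second side contains $Y$. This contradicts Lemma 7(3), so $g<i$.

By Lemma 7(1) for $p$-gates, the node through $(a,b)$ at $(i,j)$ has type I. If the lower node had type II, both nodes would be tight by Lemma 7(1). This again contradicts Lemma 7(3).

(2) Let $b\in T_y$, so that $U_k\chi_b=Q_{T_y}M_k\chi_b$. The gates of a $b$-tree at level $j$ of $q$ partition $S$ into their first sides $X$. For a switch, $M_k(1_X\chi_b)$ is a multiple of the vector $\xi$ of the lower node with digit $y+k$. That node is tight, so $Q_{T_y}$ kills this vector. For a wire $w$, the vector $M_k(1_X\chi_b)$ is a multiple of $1_X\chi_b$, and hence of $\eta_w$. ∎

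**Proposition 13.** *The following hold exactly for every $q$-gate.*

1. *All upper nodes have type I, or all lower nodes have type II.*
2. *If one upper node has type I, then all do.*

*Proof.* **Step 1: a filtration.** Let $P,Q$ belong to $p$-classes at a cut $i$, and let $\Pi=PQ$. This is an orthogonal projection by (C1). For $0\le j\le\beta$ put
$$\mathcal L_j=\sum_{P'}\operatorname{ran}\big(\Pi P'(1-Q)\big),$$
where $P'$ runs over the $q$-classes of $A$ at cut $j$. Put $\mathcal L_{\beta+1}=\operatorname{ran}\Pi$. Then $0=\mathcal L_0\subseteq\dots\subseteq\mathcal L_{\beta+1}$.

For $j\le\beta$, the orthogonal complement of $\mathcal L_j$ in $\operatorname{ran}\Pi$ consists of the vectors $v$ with $P'v\in\operatorname{ran}\Pi$ for all $P'$ at cut $j$. It is therefore invariant under these $P'$. By (C2), $\mathcal L_j$ is invariant under all $Q'$ at cut $j$. We shall prove the following for $1\le j\le\beta$.

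> $(H_j)$ For every $i,P,Q$, the space $\mathcal L_j$ is invariant under all $Q'$ at cut $j-1$.

Note that $(H_{\beta+1})$ is trivial. Under $(H_{h+1})$, the space $\mathcal L_{h+1}\ominus\mathcal L_h$ is invariant under all $P'$ and $Q'$ at cut $h$. These commute, so that space has an orthogonal basis of common vectors of nodes at $(i,h)$.

We argue by induction. Fix $j$, and assume $(H_h)$ for $h<j$.

**Step 2: a node $X\times Y$ at $q$-cut $j-1$ that is not of type II modulo $\mathfrak J$ is exactly of type I.**

The range of $Q_YP_X(1-Q)$ lies in $\mathcal L_{j-1}$. Suppose this operator is nonzero. Then $(1-Q)P_XQ_Yv\ne0$ for a common vector $v$ of a node $X'\times Y'$ at the same $p$-cut and a smaller $q$-cut. This forces $Y'\subseteq Y$ and $X\subseteq X'$. The node $X'\times Y'$ is tight modulo $\mathfrak J$ by Lemma 11. By Lemma 7(1), $X\times Y$ then has type II modulo $\mathfrak J$, a contradiction.

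**Step 3: a quadratic identity.** Fix $P,Q$ at cut $i$, and fix $S,T$ at level $j$ of $q$. Let $X$ and $Y$ be given by $P_X=PP_S$ and $Q_Y=QQ_T$. Put
$$L_k=Q_T(1-Q)PM_kQ=(1-Q)PM_kQ\,Q_T.$$
The two expressions agree by (C2), which also shows that $L_0$ has degree $0$. By (1) and Lemma 5, for $k\ne0$ we have $L_k=D_k+F_k$, with $\deg D_k=0$ and $\deg F_k=k$.

Insert $Q+(1-Q)$ between the factors of $M_{2k}=M_kM_k$. Since $P$ commutes with $Q$ and $M_k$, we obtain
$$L_{2k}=L_k(U_k+V_k)Q+(1-Q)(U_k+V_k)L_k.$$
As $q$ is odd, the part of degree $0$ is
$$D_{2k}=D_kU_kQ+(1-Q)U_kD_k.\tag{5}$$

**Step 4: if $X$ and $Y$ both branch, then $D_k=0$ for all $k\ne0$.**

We first show that $L_k\eta_w=L_k^*\eta_w=0$ exactly, for every wire $w$ in Lemma 12(2). Let $w$ be at $p$-cut $g$, with $p$-class projections $P_w,Q_w$. Put $u=Q_w\delta_{a_w}$. Then $\eta_w=Q_Tu$ and $P_wu=u$, so
$$L_k\eta_w=Q_T(1-Q)M_kQPu,\qquad L_k^*\eta_w=Q_YM_{-k}(1-Q)Pu.$$
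If $PP_w=0$, both vectors vanish.

Suppose $PP_w\ne0$. Since $X$ branches and $X_w$ does not, we have $g>i$ and $Pu=u$. Since $Y$ branches and $Y_w$ does not, we have $QQ_w=0$. Hence $L_k\eta_w=0$, and $L_k^*\eta_w$ is a multiple of $Q_YP_{X_w}Q_w\delta_{a_w}$.

Let $Y^+\supseteq Y$ be the class at $(g,j)$, with $p$-class projection $Q^+$. Then $Q^+Q_w=0$. By Lemma 12(1) and Step 2, all lower nodes of the gate $X_w\times Y^+$ are exactly of type I. So $(1-Q^+)P_{X_w}Q_{Y^+}=0$. Taking adjoints gives $Q_YP_{X_w}Q_w=0$, and hence $L_k^*\eta_w=0$.

Each $\eta_w$ lies in a single space $\operatorname{ran}Q_{T_y}$. Separating degrees gives $D_k\eta_w=D_k^*\eta_w=0$.

Let $\mathfrak a\subseteq\mathcal O$ be the ideal generated by the entries of all $D_k$. By Lemma 12(2), the entries of $D_kU_k$ lie in $\mathfrak J\mathfrak a$. The same holds for $U_kD_k=(D_k^*U_{-k})^*$, because $\mathfrak J$ is stable under conjugation. Doubling permutes the nonzero residues modulo $q$, so (5) gives $\mathfrak a\subseteq\mathfrak J\mathfrak a$. By Nakayama's lemma, $\mathfrak a=0$.

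**Step 5: proof of $(H_j)$.** The space $\mathcal L_j$ is spanned by the ranges of the $L_k^*$, over all $S$, $T$ and $k\in\mathbb Z_q$. Each of these ranges is invariant under the $Q_{T_y}$:

- if $X$ does not branch, then $L_k$ is a multiple of $L_0$, which has degree $0$;
- if $Y$ does not branch, then the range lies in a single $\operatorname{ran}Q_{T_y}$;
- if both branch, then $L_k$ has degree $k$ by Step 4.

This completes the induction.

**Step 6: proof of part 1.** The space $\operatorname{ran}\Pi$ now has an orthogonal basis of common vectors $v_\nu$ of nodes $X_\nu\times Y_\nu$. By Lemma 11 these rectangles are pairwise disjoint. Let $\pi_\nu$ be the orthogonal projection onto the line through $v_\nu$. Then
$$P_{X_\nu}Q_{Y_\nu}=P_{X_\nu}\Pi\, Q_{Y_\nu}=\pi_\nu.$$
The rectangles cover the product of the two $p$-classes, because $P_{\{a\}}\Pi\, Q_{\{b\}}=P_{\{a\}}Q_{\{b\}}\ne0$ for every $(a,b)$ in that product.

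Consider those rectangles that meet a gate $X\times Y$ at $p$-cut $i$ and level $j$. One at a $q$-cut $\ge j$ would intersect one at a $q$-cut $\le j-1$, so only one kind occurs.

In the first case each $X_x$ is a disjoint union of sets $X_\nu$ with $Y_\nu\supseteq Y$. Then $P_{X_x}Q_Y=\sum\pi_\nu Q_Y$, and all upper nodes satisfy (I). In the second case, dually, all lower nodes satisfy (II\*).

**Step 7: proof of part 2.** If $X$ does not branch, there is only one upper node. If $X$ branches and $Y$ does not, then no upper node has type I, by the dual of Lemma 12(1).

Suppose both branch. Then $L_k$ has degree $k$ for every $k\in\mathbb Z_q$. Let $b\in Y$ and $b_0\in T\setminus Y$. By (1), $\chi'_{b-b_0}(X_x)$ is independent of $x$. So $\chi_{b-b_0}(X_x)$ vanishes for all $x$ or for none. By Lemma 5, these are the only sums that can violate (I). ∎

Proposition 13 also applies to the dual pair, and with $p$ and $q$ exchanged.

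**Proof of Theorem 3 for $r=2$.** Fix $b\in B$. We construct a $b$-tree in which every switch divides its first side into equal parts. The root is exactly tight, and it equals $A\times\{b\}$ by Lemma 11.

Suppose we have reached an exactly tight node at $(i,j)\ne(\alpha,\beta)$. If $j<\beta$, consider the $q$-gate of which it is a lower node. By the dual of Proposition 13(2), all lower nodes of this gate satisfy (II\*) exactly. Summing over them shows that all $q$-children are exactly of type II. By Proposition 13(2), either all $q$-children are exactly tight or none is exactly of type I. The first alternative holds if $i=\alpha$. The symmetric statements hold for the $p$-children.

If all $q$-children, or all $p$-children, are exactly tight, pass to them. They share their second side, so their first sides have equal size by Lemma 11.

Otherwise, Proposition 13(1) for both primes shows that all grandchildren are exactly tight. They share a second side $Y^+$, so their first sides have equal size. By Proposition 8, one of the two gates above our node is a wire or a switch, say the $p$-gate. By Lemma 7(3), the $q$-gate above each $p$-child is also a wire or a switch. Which of the two it is depends only on $Y^+$. So all $p$-children contain equally many grandchildren, and both steps divide into equal parts. Take these two steps and continue from the grandchildren. This completes the construction.

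Now let $b'\in B\setminus\{b\}$, and let $\chi^{\rm odd}$ be the odd-order part of $\chi_{b-b'}$. Along each branch the second side grows from $\{b\}$ to $B$. Stop at the gate where $b'$ enters it. This gate is a switch for some $\ell\in\{p,q\}$, and $b,b'$ have different digits $y,y'$ at its level.

On the first side $X$ of this switch, $\chi^{\rm odd}$ is a constant multiple of $e^{2\pi i\,x(y-y')/\ell}$, and the digit $x$ is equidistributed. So $\chi^{\rm odd}(X)=0$ in $K$. These sets $X$ partition $A$, and hence $\chi^{\rm odd}(A)=0$.

The matrix obtained by deleting the $2$-coordinate therefore has orthogonal columns. As before, the deletion is injective on $A$ and on $B$. ∎

## 6. Proofs of the main results

**Proof of Theorem 1.** Use Theorem 3 to delete each odd prime of $N$ that does not divide $m$. If $N$ is even and $m$ is odd, at most two odd primes remain, and Theorem 3 deletes the prime $2$ as well.

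We obtain a quotient map $\pi:\mathbb Z_N\to\mathbb Z_{N_0}$ that is injective on $A$, where $N_0$ has at most two prime factors. The set $\pi(A)$ has a spectrum determined by $B$. By Proposition 10, $\pi(A)\oplus C=\mathbb Z_{N_0}$ with $C$ determined by $B$. Then $A\oplus\pi^{-1}(C)=\mathbb Z_N$. ∎

**Proof of Theorem 4.** Tilings lift as in the preceding proof. So by Theorem 3 we may delete the primes of $d$ that do not divide $m$, and assume that $d\mid m$.

Let $I$ be the set of levels $j$ such that the characters of order $p^j$ sum to zero on $A$. The polynomials $\Phi_{p^j}$ with $j\in I$ divide the mask polynomial $\sum_{a\in A}t^a$. Evaluating at $1$ gives $p^{|I|}\mid m$, and hence $dp^{|I|}\mid m$.

Split $B$ into $d$ slices according to the $\mathbb Z_d$-coordinate. Distinct points $b,b'$ of one slice satisfy $\operatorname{lev}_p(b,b')\in I$. So each slice has at most $p^{|I|}$ points, and $m=dp^{|I|}$.

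Let $C$ consist of the elements of $\mathbb Z_{p^n}\times\{0\}$ with $y_j=0$ for all $j\in I$. Then $|B||C|=p^nd$ and $(B-B)\cap(C-C)=\{0\}$, so $B$ tiles. By duality, $A$ tiles. ∎

**Proof of Corollary 2.** We use the following known facts.

- If a finite set of integers has a spectrum $\Gamma\subset\mathbb R/\mathbb Z$ with $0\in\Gamma$, then $\Gamma\subset\mathbb Q/\mathbb Z$ ([6, Theorem 1.2]; see also [10, Corollary 7.2]).
- A finite tile of $\mathbb Z$ whose cardinality has at most two prime factors is spectral [1, 9].
- A finite set $A\subset\mathbb Z$ is spectral if and only if $A+[0,1)$ is spectral [2, Section 2].
- Let $\Omega$ be bounded, of measure $1$, with spectrum $\Gamma+m\mathbb Z$, where $0\in\Gamma\subset[0,m)$. Then for almost every $x\in[0,1/m)$, the set $\Omega_x=\{k\in\mathbb Z:x+k/m\in\Omega\}$ has $m$ elements and spectrum $\Gamma/m$ [2, Section 2].

Let $A$ be a set of $m$ integers with a spectrum $\Gamma$ containing $0$. Choose $N$ with $N\Gamma\subset\mathbb Z$. Nonsingularity of the character matrix shows that $A$ is injective modulo $N$, and $(A\bmod N,\,N\Gamma)$ is a spectral pair. By Theorem 1, $A$ tiles $\mathbb Z$ with an $N$-periodic complement that depends only on $\Gamma$.

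Also, $A+[0,1)$ tiles $\mathbb R$ if and only if $A$ tiles $\mathbb Z$, as one sees by restricting a tiling to a generic coset of $\mathbb Z$. Together with the second and third facts, this proves part 1.

In part 2, translate the spectrum so that it contains $0$. Almost all sets $\Omega_x$ have a common spectrum, and hence a common complement $C\subset\mathbb Z$. Then $\Omega$ tiles $\mathbb R$ by the translations in $C/m$. ∎
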